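\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,a4}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\cZ}{\mathscr Z}
\newcommand{\cH}{\mathscr H}
\newcommand{\cN}{\mathscr N}
\newcommand{\cE}{\mathscr E}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\lang}{\longrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Mod}{Mod}

\theoremstyle{plain}
\newtheorem{itheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
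\newtheorem{example}[theorem]{Example}

\title{On the finiteness of tame cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\'Etale cohomology with coefficients in $\Z/p\Z$ loses its finiteness properties when $p$ occurs as a residue characteristic: already $H^1_\et(\A^1_{\F_p},\Z/p\Z)$ is infinite. The cause is wild ramification at infinity, and tame cohomology was introduced to remove it \cite{Hue21,HS21}. One therefore expects the tame cohomology groups of an arithmetic scheme to be finite in all degrees. We prove that they are.

For a morphism of schemes $X\to S$, let $\Spa(X,S)$ be the discretely ringed adic space of valuations on the residue fields of $X$ with a center on $S$ \cite{Te11}. Its \emph{tame site} $\Spa(X,S)_t$ consists of the \'etale morphisms whose valued residue field extensions are at most tamely ramified \cite{Hue21}. Sending an \'etale $S$-scheme $T$ to $\Spa(X_T,T)$ defines a morphism of sites
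\[
u:\ \Spa(X,S)_t\lang S_\et .
\]
Our main result extends Deligne's finiteness theorem for constant sheaves to coefficients which need not be invertible.

\begin{itheorem}[Finiteness]\label{main}
Let $\Lambda$ be a field or an excellent Dedekind domain and let $X\to S$ be a separated morphism of $\Lambda$-schemes of finite type. Then $R^qu_*(\Z/n\Z)$ is constructible for all $q\ge 0$ and all $n\ge 1$.

In particular, the groups $H^q_t(\Spa(X,S),\Z/n\Z)$ are finite if $S$ is the spectrum of the ring of integers of a number field or of a non-archimedean local field.
\end{itheorem}

For $n$ invertible on $S$ this is \cite{De77}. For the remaining primes, the natural approach is to choose a regular compactification and to apply a purity theorem. In characteristic $p$, purity was proved by K.~H\"ubner assuming resolution of singularities \cite{Hue21}, see also \cite{HS21}. In mixed characteristic, resolution is available up to dimension three \cite{CP19}, and the finiteness results in arbitrary dimension that we know of concern the tame fundamental group, hence degree one \cite{Sch02,KS10,AHLS26}. The closest work in higher degree is due to Merici, R\"ulling and Saito \cite{MRS26b}. For smooth varieties over a $p$-adic field, they show that the tame cohomology of the sheaf of topologically nilpotent functions is a birational invariant and is finitely generated up to bounded torsion. As they point out, their method does not apply to $\O^+$, which is the sheaf related to $\Z/p\Z$ by Artin--Schreier theory on $\O^+/p$.

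We do not use resolution. Instead we prove purity for towers of semistable curves, reach such a tower by a Galois alteration \cite{dJ97}, and return by Smith theory. The last step is not affected by the divisibility of the degree by $p$, nor by inseparability. Finite quotients of de Jong's towers were used in a similar way by Berkovich \cite{Be99} to study the topology of analytic spaces. The purity statement contains the following case.

\begin{itheorem}[Purity]\label{purity}
Let $R$ be a henselian discrete valuation ring with uniformizer $\varpi$ and residue field $k$ of characteristic $p>0$. Let $X$ be a separated $R$-scheme of finite type which is Zariski locally \'etale over $R[x_1,\dots,x_d]/(x_1\cdots x_r-\varpi)$ for some $1\le r\le d$, for example a smooth $R$-scheme. Then, for every dense open $U\subset X$ and all $q$ and $m$, the restriction map
\[
H^q_t(\Spa(X,R),\Z/p^m\Z)\lang H^q_t(\Spa(U,R),\Z/p^m\Z)
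\]
is an isomorphism. If $X$ is proper, both groups equal $H^q_\et(X_k,\Z/p^m\Z)$.
\end{itheorem}

From Theorem~\ref{main} we deduce a higher dimensional version of the finiteness theorem of Shafarevich and Koch for generators and relations of tame pro-$p$ Galois groups of number fields \cite[Ch.~11]{Ko02}. The tame fundamental group is recalled in Section~\ref{finsec}.

\begin{itheorem}\label{pi1}
Let $X$ be a connected, separated scheme of finite type over $\Z$. For every prime number $p$, the maximal pro-$p$ quotient of $\pi_1^t(X/\Z)$ is finitely presented.
\end{itheorem}

\section{The limit over all compactifications}\label{limsec}

We fix a prime number $p$. All schemes are quasi-compact and quasi-separated. We write $Y_p=Y\otimes\F_p$ and $H^q(Y)=H^q_\et(Y,\F_p)$.

Let $X\to S$ be separated and of finite type. A \emph{compactification} is a proper $S$-scheme $\bar X$ containing $X$ as a schematically dense open subscheme. Compactifications exist and form a cofiltered system. An ideal sheaf on $\bar X$ is \emph{admissible} if it is of finite type and its zero set does not meet $X$. The blow-ups of a given $\bar X$ in admissible ideals are cofinal \cite[0F41, 081T]{Stacks}. In particular, we may always assume that $\bar X\smallsetminus X$ is the support of an effective Cartier divisor. We put
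\[
\cZ(X/S)=\varprojlim_{\bar X}\,(\bar X_p)_\et,\qquad
\bar H^q(X/S)=\varinjlim_{\bar X}H^q(\bar X_p).
\]
Both are functorial in the morphism $X\to S$. The first limit is a limit of topoi, for which we use the following facts from \cite[VI, \S\S8, 9]{SGA4}. It is coherent and hence has enough points. Its points are the compatible systems of geometric points of the $\bar X_p$. Cohomology and higher direct images on such limits are the colimits of those at finite level. Thus $\bar H^q(X/S)=H^q(\cZ(X/S),\F_p)$.

\begin{lemma}\label{bc}
\textup{(i)} If $T\to S$ is \'etale, the schemes $\bar X\times_ST$ are cofinal among the compactifications of $X_T\to T$.

\textup{(ii)} If $S'=\varprojlim S_i$ is a cofiltered limit of $S$-schemes with affine transition maps, then $\bar H^q(X_{S'}/S')=\varinjlim\bar H^q(X_{S_i}/S_i)$.
\end{lemma}

\begin{proof}
(i) Let $P\to\bar X_T$ be a morphism of compactifications. Then $P\to\bar X$ is \'etale over $X$. We apply the flattening theorem of Raynaud and Gruson \cite[081R]{Stacks}. After replacing $\bar X$ by an admissible blow-up and $P$ by its strict transform, $P$ is flat and of finite presentation over $\bar X$, hence over $\bar X_T$. Being proper, and an isomorphism over the schematically dense open $X_T$, the morphism $P\to\bar X_T$ is then an isomorphism.

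(ii) Fix $\bar X$ and let $P_i$ and $P'$ be the schematic closures of $X_{S_i}$ and $X_{S'}$ in the base changes of $\bar X$. Then $P'=\varprojlim P_i$. Every admissible ideal on $P'$ comes from one on some $P_i$, and its blow-up is the limit of the corresponding blow-ups of the $P_j$, with affine transition maps. \'Etale cohomology commutes with such limits.
\end{proof}

\begin{definition}
A \emph{test pair} $(L,V)$ consists of a strictly henselian valuation ring $V$ of residue characteristic $p$ and its fraction field $L$, such that $L=V[1/g]$ for some $g\in V$. We allow $V=L$.
\end{definition}

Let $\xi$ be a point of $\cZ(X/S)$. We put
\[
A^+=\varinjlim_{\bar X}\O^{sh}_{\bar X,\xi},\qquad A=A^+[1/g],
\]
where $g$ is a local equation of a boundary divisor on some $\bar X$. The ring $A^+$ is strictly henselian, $g$ is not a zero divisor, and $\Spec A=X\times_{\bar X}\Spec A^+$. The next lemma is the \'etale version of \cite[Prop.~2.2.1]{Te11}.

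\begin{lemma}\label{points}
The ring $A$ is local, its maximal ideal $\m$ is contained in $A^+$, and $(L,V)=(A/\m,A^+/\m)$ is a test pair.
\end{lemma}

\begin{proof}
By Lemma~\ref{bc}\,(i), applied to the \'etale neighbourhoods of $\xi$ in the $\bar X$, every finitely generated ideal of $A^+$ containing a power of $g$ is principal. For $a=b/g^n\in A$, the ideal $(b,g^n)$ is therefore generated by $b$ or by $g^n$. So either $a\in A^+$, or $a$ is a unit of $A$ with inverse in $A^+$. In particular, all non-units of $A$ lie in the maximal ideal of $A^+$. Two of them cannot add up to $1$, hence $A$ is local. The same dichotomy shows that $V$ is a valuation ring of $L$.
\end{proof}

\begin{lemma}\label{fibre}
Let $Y\to X$ be proper and let $f:\cZ(Y/S)\to\cZ(X/S)$ be the induced morphism. Then $(R^qf_*\F_p)_\xi=\bar H^q(Y_L/V)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{bc}\,(i), the stalk is the colimit of the groups $\bar H^q(Y\times_{\bar X}T/T)$, where $T$ runs through the affine \'etale neighbourhoods of $\xi$ in the various $\bar X$. By Lemma~\ref{bc}\,(ii), it equals $\bar H^q(Y_A/A^+)$.

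Let $P$ be a compactification of $Y_A$ over $A^+$. As $Y_A$ is proper over $A$, we have $P[1/g]=Y_A$, and $\O_P$ has no $g$-torsion. Since $\m=g\m$, the sheaf $\O_P/\m\O_P$ has no $g$-torsion either. So $P_V$ is a compactification of $Y_L$ over $V$. Since $A^+/g^n=V/g^n$ for all $n$, every admissible ideal on $P_V$ lifts to an admissible ideal on $P$. If $P'$ is the blow-up of the lift, the given ideal becomes invertible on $P'_V$. Hence the $P_V$ are cofinal among the compactifications of $Y_L$. Finally, by proper base change, $P_p$ and $(P_V)_p$ both have the cohomology of their common closed fibre.
\end{proof}

\begin{corollary}\label{mv}
Let $X'\to X$ be proper and let $D\subset X$ be a closed subscheme with preimage $D'$. Assume that $X'\smallsetminus D'\to X\smallsetminus D$ is a universal homeomorphism. Then there is a natural long exact sequence
\[
\cdots\to\bar H^q(X/S)\to\bar H^q(X'/S)\oplus\bar H^q(D/S)\to\bar H^q(D'/S)\to\cdots .
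\]
\end{corollary}

\begin{proof}
The derived direct images of $\F_p$ from $X$, $X'$, $D$ and $D'$ form a square of complexes on $\cZ(X/S)$. We check that it is homotopy cartesian at $\xi$, using Lemma~\ref{fibre}. If $\Spec L$ maps to $D$, then $D_L=\Spec L$ and $D'_L=X'_L$. Otherwise $D_L$ and $D'_L$ are empty and $X'_L$ is a connected, finite $L$-scheme. Its compactifications are finite over $V$ and connected, hence strictly henselian, and so they have the cohomology of a point.
\end{proof}

By a \emph{system} over $S$ we mean a cofiltered system $\mathbf X=(X_i)$ of separated $S$-schemes of finite type with proper transition maps. We put $\cZ(\mathbf X/S)=\varprojlim\cZ(X_i/S)$ and $\bar H^q(\mathbf X/S)=\varinjlim\bar H^q(X_i/S)$.

\begin{definition}
A system $\mathbf F$ of proper schemes over a field $k$ is \emph{acyclic} if, for every test pair $(L,V)$ and every embedding $k\to L$, we have $\bar H^0(\mathbf F_L/V)=\F_p$ and $\bar H^q(\mathbf F_L/V)=0$ for $q>0$.
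\end{definition}

The valuation is not required to be trivial on $k$. By definition, acyclicity is preserved by field extensions.

\begin{corollary}\label{leray}
Let $(Y_i\to X_i)$ be a morphism $\mathbf Y\to\mathbf X$ of systems over $S$, with all $Y_i\to X_i$ proper. Assume that for every field $k$ and every compatible family of $k$-points of the $X_i$, the system of fibres is acyclic. Then $\bar H^q(\mathbf X/S)\to\bar H^q(\mathbf Y/S)$ is an isomorphism for all $q$.
\end{corollary}

\begin{proof}
A point $\xi$ of $\cZ(\mathbf X/S)$ gives rings $A_i^+\subset A_i$ and test pairs $(L_i,V_i)$. For a transition map $X_j\to X_i$, the homomorphism $A_i^+\to A_j^+$ is local. If $A_i=A_i^+[1/g]$, then $A_j=A_j^+[1/g]$ by properness. The homomorphism $A_i\to A_j$ is local as well: if $a\in\m_i$ became a unit in $A_j$, then some $a/g^n\in\m_i$ would become a unit in $A_j^+$. Hence $(L,V)=\varinjlim(L_i,V_i)$ is a test pair, and we have compatible $L$-points of the $X_i$. By Lemmas~\ref{fibre} and~\ref{bc}\,(ii), the stalk at $\xi$ of the $q$-th direct image of $\F_p$ from $\cZ(\mathbf Y/S)$ is
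\[
\varinjlim\bar H^q(Y_{i,L_i}/V_i)=\varinjlim\bar H^q(Y_{i,L}/V).
\]
By assumption, this is $\F_p$ for $q=0$ and zero otherwise.
\end{proof}

\section{Tame versus \'etale}

We need three basic properties of the tame site, all from \cite{Hue21}.
\begin{itemize}
\item[(T1)] If $p$ is invertible on $S$, then $H^q_t(\Spa(X,S),\F_p)=H^q_\et(X,\F_p)$.
\item[(T2)] The groups $H^q_t(\Spa(A,A^+),\F_p)$ commute with filtered colimits of discrete Huber pairs $(A,A^+)$.
\item[(T3)] The set of points at which an \'etale morphism is tame is open.
\end{itemize}

\begin{lemma}\label{local}
For the pair $(A,A^+)$ of Lemma~\ref{points}, the group $H^q_t(\Spa(A,A^+),\F_p)$ is $\F_p$ for $q=0$ and zero for $q>0$.
\end{lemma}

\begin{proof}
The ring $A^+$ is henselian along $\m$, hence so is $A$. A finite, tamely ramified Galois extension $(L',V')$ of $(L,V)$ thus lifts to a finite \'etale Galois extension $A'$ of $A$. Let $A'^+\subset A'$ be the preimage of $V'$. Every point of $\Spa(A',A'^+)$ specializes to the point defined by $V'$. So $\Spa(A',A'^+)\to\Spa(A,A^+)$ is tame by (T3). Over the colimit of the pairs $(A',A'^+)$, every tame covering has a section. By (T2) and the Hochschild--Serre spectral sequence, the groups in question are therefore $H^q(\Gal(L^t/L),\F_p)$, where $L^t$ is the maximal tame extension. As $V$ is strictly henselian of residue characteristic $p$, this Galois group has order prime to $p$.
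\end{proof}

Let $\cH^q(X/S)$ be the sheaf on $S_\et$ associated with $T\mapsto\bar H^q(X_T/T)$. It is supported on $S_p$. By Lemma~\ref{bc}\,(i), it is the $q$-th direct image of $\F_p$ under $\rho:\cZ(X/S)\to(S_p)_\et$. The following proposition is a variant of \cite[Theorem~7.2]{MRS26a}.

\begin{proposition}\label{compare}
For $X\to S$ separated and of finite type, we have
\[
(R^qu_*\F_p)|_{S_p}=\cH^q(X/S).
\]
If $S$ is henselian local of residue characteristic $p$, then
\[
H^q_t(\Spa(X,S),\F_p)=\bar H^q(X/S).
\]
\end{proposition}

\begin{proof}
For every compactification, $\Spa(X,S)=\Spa(X,\bar X)$. Hence $u$ factors through $\bar X_\et$. Let $K_{\bar X}$ be the restriction to $\bar X_p$ of the derived direct image of $\F_p$ on $\bar X_\et$. By proper base change, $(Ru_*\F_p)|_{S_p}$ is the derived direct image of $K_{\bar X}$. Passing to the colimit over $\bar X$, we obtain
\[
(Ru_*\F_p)|_{S_p}=R\rho_*K,
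\]
where $K$ is the colimit of the pullbacks of the $K_{\bar X}$ to $\cZ(X/S)$. By (T2), the stalk of $K$ at $\xi$ is the tame cohomology of $\Spa(A,A^+)$. So $\F_p\to K$ is a quasi-isomorphism by Lemma~\ref{local}. This proves the first assertion. The second follows because, for henselian local $S$, cohomology on $S$ and on $S_p$ can be computed at the closed point.
\end{proof}

\section{Purity}

We begin with a criterion for acyclicity in dimension one.

\begin{lemma}\label{curves}
Let $\mathbf F=(F_i)$ be a system of proper, geometrically connected schemes of dimension at most one over a field $k$. Assume that $\varinjlim H^1(F_{i,\bar k})=0$ and that the $F_i$ have a compatible family of points over some finite extension of $k$. Then $\mathbf F$ is acyclic.
\end{lemma}

\begin{proof}
Let $(L,V)$ be a test pair over $k$. The assumptions are preserved by field extensions, so we may take $k=L$. Let $L'/L$ be the finite extension in the statement. We use the $L'$-points to choose base points.

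A compactification $P$ of $F_i$ over $V$ is connected and flat, so its closed fibre $P_s$ has dimension at most one. By proper base change, $H^q(P_p)=H^q(P)=H^q(P_s)$. These groups vanish for $q\ge2$ by Artin--Schreier theory, since $P_s$ is proper over a separably closed field of characteristic $p$. It remains to treat $q=1$.

Let $\pi$ be the maximal pro-$p$ quotient of $\varprojlim_{i,P}\pi_1(P)$. Then $H^1(\pi,\F_p)=\bar H^1(\mathbf F/V)$, and $H^2(\pi,\F_p)$ injects into $\bar H^2(\mathbf F/V)=0$. So $\pi$ is a free pro-$p$ group, and it suffices to show that it is finite.

If a $\Z/p\Z$-torsor on $P$ has a section over $F_i$, then the schematic closure of that section is a compactification of $F_i$ on which the torsor is trivial. Thus $H^1(\pi,\F_p)$ injects into $\varinjlim H^1(F_i)$, which means that $\varprojlim\pi_1(F_i)\to\pi$ is surjective. By assumption, $\varprojlim\pi_1(F_{i,\bar L})$ has no nontrivial pro-$p$ quotient. Hence the surjection factors through the absolute Galois group $G_L$. Each morphism $\Spec L'\to P$ extends to the integral closure of $V$ in $L'$, which is a strictly henselian valuation ring. So the open subgroup $G_{L'}\subset G_L$ maps trivially to $\pi$, and $\pi$ is finite.
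\end{proof}

Let $Y$ be a finite disjoint union of integral schemes. A \emph{modification} of $Y$ is a compactification of $U\to Y$ for some quasi-compact dense open $U\subset Y$. The modifications form a system $\Mod(Y)$. By Lemma~\ref{bc}\,(i):
\begin{equation}\label{cof}
\text{for $T\to Y$ \'etale, $\Mod(Y)\times_YT$ is cofinal in $\Mod(T)$.}\tag{$*$}
\end{equation}

\begin{definition}
A normal, noetherian scheme $Y$ is \emph{tamely rational} (at $p$) if for every $y\in Y$ the system of fibres $(Y'_y)_{Y'\in\Mod(Y)}$ is acyclic.
\end{definition}

This condition is local for the Zariski topology. By \eqref{cof}, it is inherited by \'etale $Y$-schemes. Spectra of fields and of Dedekind domains have no nontrivial modifications and are therefore tamely rational.

\begin{proposition}\label{birat}
Let $Y$ be tamely rational, and separated and of finite type over a noetherian scheme $S$. For every dense open $U\subset Y$, the maps $\bar H^q(Y/S)\to\bar H^q(U/S)$ are isomorphisms.
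\end{proposition}

\begin{proof}
Fix a compactification $\bar Y$. A modification of $\bar Y$ is a compactification of a modification of $Y$, and such compactifications are cofinal. So Corollary~\ref{leray} gives
\[
\bar H^q(Y/S)=\bar H^q(\Mod(Y)/S)=\varinjlim_{P\in\Mod(\bar Y)}H^q(P_p).
\]
The same formula, with the same $\bar Y$, holds for $U$.
\end{proof}

By a \emph{semistable curve} we mean a flat, separated morphism of finite presentation whose geometric fibres are curves with at most ordinary double points, and whose generic fibres are smooth. Over a normal base, its total space is normal.

\begin{theorem}\label{tower}
If $C\to B$ is a semistable curve and $B$ is tamely rational, then $C$ is tamely rational.
\end{theorem}

\begin{proof}
We may assume that $B$ and $C$ are integral. Consider the pairs $(B',C')$, where $B'$ is a modification of $B$ and $C'$ is a modification of $C_{B'}$ which is flat over $B'$. By the flattening theorem, these pairs form a cofiltered system, the $B'$ are cofinal in $\Mod(B)$, and the $C'$ are cofinal in $\Mod(C)$. We have morphisms of systems
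\[
(C')\lang(C_{B'})\lang C.
\]
The second one has acyclic fibres, since $B$ is tamely rational. It suffices to show the same for the first one. Indeed, given a test pair $(L,V)$ and an $L$-point of $C$, we can then apply Corollary~\ref{leray} over $\Spec V$ to the base changes of the two systems along $\Spec L\to C$.

A compatible family of points of the $C_{B'}$ determines a valuation ring $W=\varinjlim\O_{B',b'}$ of the function field $K$ of $B$, and a point $c$ in the closed fibre of $C_W$. By flatness, $C'\times_{B'}\Spec W$ is a modification of $C_W$. These modifications are cofinal, because every ideal of finite type on $C_W$ comes from some $C_{B'}$. So we have to show that the system $(P_c)$ is acyclic, where $P$ runs through $\Mod(C_W)$. Every such $P$ is flat, hence of finite presentation over $W$, and has generic fibre $C_K$.

If $c$ is a generic point of the closed fibre, then $\O_{C_W,c}$ is a valuation ring and $P_c=\Spec k(c)$ for all $P$. Assume that $c$ is closed. We verify the hypotheses of Lemma~\ref{curves}. The $P_c$ have dimension at most one by flatness. They are geometrically connected by Zariski's connectedness theorem, as $C_W$ is normal.

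Choose $h$ in the maximal ideal of $\O_{C_W,c}$ which is not a zero divisor on the closed fibre. Near $c$, its zero scheme is flat and quasi-finite over $W$. So it contains a closed point $x$ of $C_K$ which specializes to $c$. Let $W'$ be a valuation ring of $k(x)$ with center $c$. It extends $W$, hence its residue field is finite over $k(c)$. The morphism $\Spec W'\to C_W$ lifts uniquely to each $P$. This gives the required compatible family of points.

It remains to prove that $\varinjlim H^1(P_{\bar c})=0$. By \eqref{cof}, this group does not change if we replace $C_W$ by an \'etale neighbourhood of $\bar c$. By a limit argument, we may also replace $W$ by its strict henselization. The \'etale local structure of nodes \cite[0CBY]{Stacks} thus reduces us to the case that $W$ is strictly henselian and
\[
C_W=\{xy=az^2\}\subset\P^2_W,\qquad 0\ne a\in W,
\]
where a smooth point corresponds to $a=1$. Now every $P$ has generic fibre $\P^1_K$, and a $K$-point of it extends to a section of $P\to\Spec W$. A $\Z/p\Z$-torsor on $P$ is trivial along this section. Since $\P^1_K$ is geometrically simply connected, the torsor has a section over $\P^1_K$. The closure of the latter is a modification on which the torsor is trivial. Hence $\varinjlim H^1(P)=0$.

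By proper base change, $H^1(P)=H^1(P_s)$, where $P_s$ is the closed fibre. Write $P_s=P_c\cup Q$, with $Q$ the closure of the complement of $P_c$. Then $P_c\cap Q$ is finite over a separably closed field. By the Mayer--Vietoris sequence, $H^1(P_s)\to H^1(P_c)=H^1(P_{\bar c})$ is surjective. So $\varinjlim H^1(P_{\bar c})=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{purity}]
The ring $R[x_1,\dots,x_d]/(x_1\cdots x_r-\varpi)$ is obtained from $R$ by a sequence of extensions of the forms $E\to E[x]$ and $E\to E[x,y]/(xy-a)$ with $a\ne0$. So $X$ is tamely rational by Theorem~\ref{tower}. For $m=1$, the first assertion follows from Propositions~\ref{compare} and~\ref{birat}. If $X$ is proper, it is its only compactification. Proposition~\ref{compare} and proper base change then show that the natural maps
\[
H^q_\et(X_k,\Z/p^m\Z)\longleftarrow H^q_\et(X,\Z/p^m\Z)\lang H^q_t(\Spa(X,R),\Z/p^m\Z)
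\]
are isomorphisms for $m=1$. Both statements extend to all $m$ by the five lemma.
\end{proof}

\begin{example}
Normality does not suffice for Proposition~\ref{birat}. Let $Y$ be the projective cone over an ordinary plane cubic over an algebraically closed field $k$ of characteristic $p$, and let $U$ be the complement of the vertex. Then $\bar H^1(Y/k)=H^1(Y)=0$. But $U$ is also a dense open subscheme of a ruled surface over the cubic, so $\bar H^1(U/k)=\F_p$.
\end{example}

\section{Finite quotients}

The next lemma is the \'etale form of a classical result of Smith and Floyd, and the proof follows the topological one \cite[Ch.~III]{Br72}. See \cite{Sy04} for Smith theory on algebraic varieties.

\begin{lemma}\label{smith}
Let $G$ be a finite group and $T$ a noetherian affine $\F_p$-scheme. Let $(Y_i)$ be a cofiltered system of projective $T$-schemes with $G$-action, of bounded dimension and with final object $Y$. If $H^*(Y)\to\varinjlim H^*(Y_i)$ is an isomorphism, then so is $H^*(Y/G)\to\varinjlim H^*(Y_i/G)$.
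\end{lemma}

\begin{proof}
For a compatible family $\mathscr F=(\mathscr F_i)$ of sheaves of $\F_p$-vector spaces on the $Y_i/G$, let $h^n(\mathscr F)$ be the $n$-th cohomology group of the cone of
\[
R\Gamma(Y/G,\mathscr F)\lang\varinjlim R\Gamma(Y_i/G,\mathscr F_i).
\]
It vanishes for large $n$, since a noetherian $\F_p$-scheme of dimension $d$ has $p$-cohomological dimension at most $d+1$ \cite[X, 5.1]{SGA4}. Let $\cN$ be the family of the direct images of $\F_p$ under $Y_i\to Y_i/G$. Each stalk of $\cN$ is the space of functions on a $G$-orbit, so $\cN^G=\F_p$. We know that $h^*(\cN)=0$ and have to show that $h^*(\cN^G)=0$.

First let $G=\langle\sigma\rangle$ have order $p$, and put $\tau=\sigma-1$. Let $\cE$ be the family of the direct images of $\F_p$ from the fixed schemes $Y_i^G$. At a free orbit, $\cN$ has stalk $\F_p[\tau]/(\tau^p)$ and $\cE$ has stalk zero. At a fixed point, both have stalk $\F_p$. So for $1\le a\le p-1$ we have exact sequences
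\begin{gather*}
0\lang\tau^{p-a}\cN\lang\cN\xrightarrow{(\tau^a,\,\mathrm{res})}\tau^a\cN\oplus\cE\lang0,\\
0\lang\tau^{p-1}\cN\lang\cN^G\lang\cE\lang0.
\end{gather*}
The first one gives $h^n(\tau^a\cN)\oplus h^n(\cE)\cong h^{n+1}(\tau^{p-a}\cN)$. By descending induction on $n$, all these groups vanish. The second one then gives $h^*(\cN^G)=0$.

The case of a $p$-group follows by induction, dividing first by a central subgroup of order $p$. In general, let $H\subset G$ be a $p$-Sylow subgroup. Then $h^*(\cN^H)=0$, as $\cN^H$ is the direct image of $\F_p$ from the $Y_i/H$. Averaging over $G/H$ shows that $\cN^G$ is a direct summand of $\cN^H$.
\end{proof}

\begin{proposition}\label{quot}
Let $T$ be a noetherian affine scheme of finite dimension, and let $Y$ be a tamely rational, projective $T$-scheme with an action of a finite group $G$. Put $Z=Y/G$. For every dense open $U\subset Z$, the maps $H^q(Z_p)\to\bar H^q(U/T)$ are isomorphisms.
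\end{proposition}

\begin{proof}
Let $U_Y\subset Y$ be the preimage of $U$. Let $Y'$ run through the blow-ups of $Y$ in $G$-invariant ideals which are admissible for $U_Y$. They are cofinal among the compactifications of $U_Y$, as one sees by taking the product of the conjugates of an admissible ideal. So $H^*(Y_p)=\varinjlim H^*(Y'_p)$ by Proposition~\ref{birat}. Since $\dim Y'\le\dim Y$, Lemma~\ref{smith} applies. The maps $Y'_p/G\to(Y'/G)_p$ are universal homeomorphisms, and we obtain
\[
H^*(Z_p)=\varinjlim H^*((Y'/G)_p).
\]
The $Y'/G$ are compactifications of $U$, and they are cofinal: if $J$ is an admissible ideal on $Z$ and $Y'$ is the blow-up of $J\O_Y$, then $Y'/G$ maps to the blow-up of $J$.
\end{proof}

\section{Finiteness}\label{finsec}

We use de Jong's theorem in the following form.

\begin{theorem}[{\cite[Theorem 5.9]{dJ97}}]\label{dejong}
Let $\Lambda$ be a field or an excellent Dedekind domain, and let $P$ be an integral scheme, proper and flat over $\Lambda$. There exist an integral, projective $\Lambda$-scheme $Y$ with an action of a finite group $G$, and a $G$-invariant alteration $Y\to P$, such that
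\begin{itemize}
\item[\textup{(a)}] the extension of function fields $k(Y)^G/k(P)$ is purely inseparable;
\item[\textup{(b)}] there is a tower of semistable curves $Y=Y_d\to\dots\to Y_0$, where $Y_0$ is the normalization of $\Spec\Lambda$ in a finite extension of its function field.
\end{itemize}
\end{theorem}

In \cite{dJ97}, a finite group is allowed to act on $P$ and on the base, and the generic fibre is assumed to be geometrically irreducible. To obtain the form above, one applies that statement to a component of the base change of $P$ along a suitable Galois extension, together with its stabilizer. One then pulls the tower back to the normalization of its base. By Theorem~\ref{tower}, the scheme $Y$ is tamely rational.

\begin{proof}[Proof of Theorem~\ref{main}]
The constructible sheaves on $S$ are closed under subquotients and extensions. So we may assume that $n=p$ is prime and that $S$ is affine. Over $S[1/p]$, the sheaf $R^qu_*\F_p$ is the \'etale direct image by (T1), and it is constructible by \cite[Th\'eor\`eme~1.1]{De77}. By Proposition~\ref{compare}, it remains to show that the sheaves $\cH^q(X/S)$ are constructible.

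We use induction on $\dim X$, starting with the empty scheme. By Corollary~\ref{mv}, applied over all \'etale $S$-schemes, we may replace $X$ by any proper $X$-scheme $X'$ for which there are $D$ and $D'$ as in that corollary, both of dimension less than $\dim X$. Taking for $X'$ the disjoint union of the reduced irreducible components, we may assume that $X$ is integral.

Let $\bar X$ be a compactification of $X$ over $S$, and let $P$ be a compactification of $\bar X$ over $\Lambda$. Then $P$ is flat over $\Lambda$ or is a scheme over a residue field of $\Lambda$, so Theorem~\ref{dejong} applies to it. Let $Y\to\bar X$ be the restriction of the resulting alteration to $\bar X$. The scheme $Y$ is tamely rational. It is quasi-projective over $\Lambda$ and proper over $S$, hence projective over $S$, and $G$ acts on it over $S$.

Put $Z=Y/G$ and let $X'\subset Z$ be the preimage of $X$. By (a), the proper morphism $X'\to X$ is a universal homeomorphism over a dense open subscheme. We may therefore replace $X$ by $X'$. For every affine \'etale $T\to S$, the scheme $Y_T$ is tamely rational and $Y_T/G=Z_T$. So Proposition~\ref{quot} shows that $\cH^q(X'/S)$ is the $q$-th direct image of $\F_p$ under the proper morphism $Z_p\to S_p$. This sheaf is constructible by \cite[XIV, 1.1]{SGA4}.

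The last assertion follows from the Leray spectral sequence for $u$, because constructible sheaves on the rings in question have finite cohomology groups. For number rings see \cite[II, \S\S2, 3]{Mi06}. In the local case they are Galois cohomology groups of the finite residue field.
\end{proof}

For smooth varieties over $p$-adic fields, the argument shows that a single model computes tame cohomology, whether or not there is a semistable one.

\begin{corollary}
Let $R$ be a henselian discrete valuation ring with fraction field $K$ of characteristic zero and residue field $k$ of characteristic $p$. Let $X$ be a smooth, connected, separated $K$-scheme of finite type. There is a normal, projective, flat $R$-scheme $Z$, birational to $X$, such that
\[
H^q_t(\Spa(X,R),\Z/p\Z)\cong H^q_\et(Z_k,\Z/p\Z)\quad\text{for all }q.
\]
\end{corollary}

\begin{proof}
The ring $R$ is excellent. Apply Theorem~\ref{dejong} to a compactification of $X$ over $R$ and put $Z=Y/G$. By (a), the schemes $X$ and $Z$ have a common dense open subscheme $U$. Now combine Theorem~\ref{purity} for $U\subset X$ with Propositions~\ref{compare} and~\ref{quot} for $U\subset Z$.
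\end{proof}

For connected $X$, the group $\pi_1^t(X/S)$ classifies the finite \'etale morphisms $Y\to X$ for which $\Spa(Y,S)\to\Spa(X,S)$ is tame. It is the fundamental group of the site $\Spa(X,S)_t$, see \cite{Hue21} and \cite[\S2]{AHLS26}. For regular arithmetic schemes, H\"ubner and Temkin \cite{HT26} have shown that it agrees with the curve-tame fundamental group of \cite{KS10}.

\begin{proof}[Proof of Theorem~\ref{pi1}]
Let $\pi$ be the maximal pro-$p$ quotient of $\pi_1^t(X/\Z)$. The tower of coverings belonging to $\pi$ has no nontrivial tame $\Z/p\Z$-torsor in the limit. So the Hochschild--Serre spectral sequence gives
\[
H^1(\pi,\F_p)=H^1_t(\Spa(X,\Z),\F_p),\qquad H^2(\pi,\F_p)\hookrightarrow H^2_t(\Spa(X,\Z),\F_p).
\]
By Theorem~\ref{main}, both $H^1(\pi,\F_p)$ and $H^2(\pi,\F_p)$ are finite. Their dimensions are the minimal numbers of generators and of relations of $\pi$ \cite[Ch.~6]{Ko02}.
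\end{proof}

\end{document}
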